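\documentclass[12pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Cay}{{\rm Cay}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Transfer by carries]{Transfer by carries: the rank at which elementary abelian groups lose the Cayley isomorphism property}
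\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is a long-standing problem to find, for a given prime $p$, the least rank $r$ for which $\Z_p^r$ does not have the Cayley isomorphism property. The best bounds in the literature for general $p$ are $6 \le r \le 2p+3$. We show that for almost all primes this rank has order exactly $(\log p)^{1/3}$, both for graphs and for digraphs. More precisely, we prove that (1) $\Z_p^r$ is not a CI-group if $p \ge 11$ and $r \ge 10\lceil(\log_2 p)^{1/3}\rceil + 14$, (2) the number of primes $p$ for which $\Z_p^r$ is not a (D)CI-group is $2^{\Theta(r^3)}$, and (3) for every large prime, the least rank is determined up to a factor of $2$ by a lifting problem modulo $p^2$. The examples come from a construction in which translations are twisted by the carries of addition in base $p$. The matching lower bound comes from a converse to this construction.
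\end{abstract}

\maketitle

\section{Introduction}

For a subset $S$ of a finite abelian group $G$, the \textit{Cayley digraph} $\Cay(G,S)$ has vertex set $G$ and arcs $(x,x+s)$, where $x \in G$ and $s \in S$. It is a graph when $S=-S$. The group $G$ is a \textit{DCI-group} if $\Cay(G,S) \cong \Cay(G,S')$ always implies that $S'=\alpha(S)$ for some $\alpha \in \Aut(G)$, and it is a \textit{CI-group} if this holds whenever $S=-S$. Both properties pass to subgroups. We write $\rho(p)$ for the least $r$ such that $\Z_p^r$ is not a DCI-group, and $\rho_u(p)$ for the least $r$ such that $\Z_p^r$ is not a CI-group. Thus $\rho(p) \le \rho_u(p)$.

Babai and Frankl \cite{BF} showed that, with a few small exceptions, the Sylow subgroups of a CI-group are elementary abelian. Determining $\rho(p)$ and $\rho_u(p)$ is therefore a basic step in the classification of CI-groups; see \cite[Question 8.3]{Li}. The question appears as Problem 1 in the recent paper of P\'alfy \cite{Palfy}. The case $p=2$ was settled by Nowitz \cite{Nowitz} and by Conder and Li \cite{CL}. For odd $p$, Hirasaka and Muzychuk \cite{HM} proved that $\rho(p) \ge 5$, and Feng and Kov\'acs \cite{FK} that $\rho(p) \ge 6$. In the other direction, Muzychuk \cite{Muz} gave an upper bound that is exponential in $p$. It was lowered to $4p-2$ by Spiga \cite{Spiga} and to $2p+3$ by Somlai \cite{Somlai}.

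We prove upper and lower bounds that agree up to a constant factor for almost all primes.

\begin{thm}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] If $p \ge 11$ is prime and $r \ge 10\lceil(\log_2 p)^{1/3}\rceil+14$, then $\Z_p^r$ is not a CI-group.
\item[(ii)] There is an absolute constant $C$ such that, for every $r$,
\[ \sum_{p \,:\, \rho(p) \le r} \log_2 p \le 2^{Cr^3}. \]
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
For every $\varepsilon>0$ there is a constant $c>0$ such that, for every $x$, all but at most $x^\varepsilon$ of the primes $11 \le p \le x$ satisfy
\[ c(\log_2 p)^{1/3} \le \rho(p) \le \rho_u(p) \le 10\lceil(\log_2 p)^{1/3}\rceil+14. \]
Moreover, as $r \to \infty$, the number of primes $p$ for which $\Z_p^r$ is not a DCI-group (respectively, not a CI-group) is $2^{\Theta(r^3)}$.
\end{cor}

Our construction resembles the \textit{combinatorial transfer method} of Swartz, Davis, Polhill, and Smith \cite{SDPS}. One passes from a subset of $G$ to its Cayley digraph, finds a second regular group $\calG$ of automorphisms, and reads off a subset of $\calG$. The key idea of \cite{SDPS} is to build $\calG$ into the construction instead of searching for it. The subset is assembled from cosets of hyperplanes, arranged so that a normal subgroup of the translations can be kept while the other translations are twisted. In \cite{SDPS} the twists are automorphisms of $G$, and the aim is to obtain difference sets in a nonabelian group $\calG$.

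Here we want $\calG$ to be another copy of $G$, but with a connection set that no group isomorphism produces (compare Babai's criterion \cite{Babai}). For this we twist by carries. The data needed are as follows. Let $U=\F_p^d$, and let $W$ be a finite vector space over $\F_p$. A tilde over a vector of $U$ or a linear form on $U$ denotes a lift with integer coordinates. A \textit{carry system} on $(U,W)$ consists of pairs $(u_i,\lambda_i) \in U \times W^*$, $1 \le i \le n$, and pairs $(\xi_j,w_j) \in U^* \times W$, $1 \le j \le m$, satisfying:
\begin{itemize}
\item[(C1)] $\lambda_i(w_j)\,\xi_j(u_i)=0$ for all $i$ and $j$,
\item[(C2)] $\sum_i \lambda_i \otimes u_i=0$ and $\sum_j w_j \otimes \xi_j=0$, and
\item[(C3)] $\sum_{i,j} \lambda_i(w_j) \cdot \bigl(\tilde\xi_j(\tilde u_i)/p\bigr) \neq 0$ in $\F_p$.
\end{itemize}
In sums such as the one in (C3), we omit the terms with $\lambda_i(w_j)=0$. In the other terms $\tilde\xi_j(\tilde u_i)/p$ is an integer by (C1), and the sum does not depend on the lifts by (C2). The \textit{dimension} of the system is $\dim U+\dim W$.

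\begin{thm}\label{thm:transfer}
Let $p \ge 11$ be prime. If there is a carry system over $\F_p$ of dimension at most $r$, then $\Z_p^r$ is not a CI-group.
\end{thm}

We also prove a converse: unless $p$ is small compared with $r$, every failure of the DCI property gives rise to a carry system.

\begin{thm}\label{thm:converse}
Let $r \ge 2$, and let $p>r^{6r^2}$ be prime. If $\Z_p^r$ is not a DCI-group, then there is a carry system over $\F_p$ with $\dim U, \dim W \le r$ and $n,m \le r^2+1$.
\end{thm}

Theorem \ref{thm:transfer} is proved in Section \ref{sect:transfer}. The rest of the argument has four parts.
\begin{itemize}
\item[(1)] We store $k^3$ binary digits of $p$ in the vanishing minors of a matrix with $O(k)$ rows and columns. This gives a carry system of dimension $O((\log p)^{1/3})$ (Section \ref{sect:small}).
\item[(2)] We show that a $p$-group of permutations containing the translations acts on suitable sections by polynomial maps of small degree (Section \ref{sect:pgroups}).
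\item[(3)] We use this to prove Theorem \ref{thm:converse} (Section \ref{sect:converse}).
\item[(4)] The carry system in Theorem \ref{thm:converse} has only $O(r^3)$ coordinates. We bound the product of the primes for which such a system exists, and we deduce Theorem \ref{thm:main}(ii) (Section \ref{sect:count}).
\end{itemize}
Section \ref{sect:future} lists some questions that remain open.

\section{Proof of Theorem \ref{thm:transfer}}\label{sect:transfer}

As in the examples of Muzychuk, Spiga, and Somlai (see \cite{Somlai} for a uniform account), our connection sets are unions of affine subspaces of $U \times W$, and the isomorphism has the form $(x,w) \mapsto (x,w+F(x))$. What is new is the choice of $F$.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
After adding to $W$ a direct summand on which every $\lambda_i$ vanishes, we may assume that $G=U \times W$ has rank $r$. Fix lifts $\tilde\xi_j$, and define $F: U \to W$ by
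\[ F(x)=\sum_j \left\lfloor \frac{\tilde\xi_j(\tilde x)}{p} \right\rfloor w_j. \]
Replacing $\tilde x$ by $\tilde x+p\tilde v$ adds $\sum_j \xi_j(v)w_j=0$, so $F$ is well defined, and $F(0)=0$. Put $c_i=\sum_j \lambda_i(w_j)\,\tilde\xi_j(\tilde u_i)/p$. If $\lambda_i(w_j) \neq 0$, then $p$ divides $\tilde\xi_j(\tilde u_i)$. Hence
\begin{equation}\label{eq:slope}
\lambda_iF(x+tu_i)=\lambda_iF(x)+tc_i \qquad (x \in U,\ t \in \F_p),
\end{equation}
and $\sum_i c_i \neq 0$ by (C3). For nonzero $u \in U$, let $W_u$ be the set of $w \in W$ such that $\lambda_i(w)=0$ whenever $\langle u_i\rangle=\langle u\rangle$. By \eqref{eq:slope},
\begin{equation}\label{eq:cocycle}
F(x+u)-F(x)-F(u) \in W_u \qquad (x \in U).
\end{equation}

Choose a set $\Omega=-\Omega$ of nonzero vectors of $U$ that has exactly
\begin{itemize}
\item four points on the line $\langle e_1\rangle$,
\item six points on each line $\langle e_k\rangle$, $2 \le k \le d$,
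\item eight points on each line $\langle e_k+e_{k+1}\rangle$, $1 \le k<d$,
\item two points on every other line spanned by some $u_i$,
\end{itemize}
and no further points. Since $p \ge 11$, the set $\Omega \cup \{0\}$ contains no line. Define
\[ S=\{(0,w): w \neq 0\} \cup \{(u,w): u \in \Omega,\ w \in W_u\}, \qquad \psi(x,w)=(x,w+F(x)), \]
and let $S'=\psi(S)$. Then $S=-S$, and \eqref{eq:cocycle} shows that $\psi$ is an isomorphism from $\Cay(G,S)$ to $\Cay(G,S')$.

Suppose that $\alpha(S)=S'$ for some $\alpha \in \Aut(G)$. The projection of $\alpha(W)$ to $U$ is a subspace contained in $\Omega \cup \{0\}$, so $\alpha(W)=W$. The map induced by $\alpha$ on $U$ preserves $\Omega$. It therefore fixes $\langle e_1\rangle$, permutes the coordinate axes, and permutes the lines $\langle e_k+e_{k+1}\rangle$. An automorphism of a path that fixes an end is trivial, so all of these lines are fixed, and the induced map is a nonzero scalar $a$. Thus $\alpha(u,0)=(au,Lu)$ for some linear map $L: U \to W$.

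For $u \in \Omega$ we have $(u,0) \in S$, so $Lu-F(au) \in W_u$. Taking $u \in \langle u_i\rangle$ and using \eqref{eq:slope}, we obtain $\lambda_i(Lu_i)=ac_i$. (If $u_i=0$, both sides vanish by \eqref{eq:slope}.) By (C2), it follows that $a\sum_i c_i=\sum_i \lambda_i(Lu_i)=0$, a contradiction.
\end{proof}

\begin{rem}
The second regular subgroup $\calG=\psi^{-1}G\psi$ of $\Aut(\Cay(G,S))$ consists of the maps
\[ (x,w) \mapsto \Bigl(x+u,\ w+v-\sum_j \epsilon_j(x,u)w_j\Bigr), \qquad (u,v) \in U \times W, \]
where $\epsilon_j(x,u) \in \{0,1\}$ is the carry that occurs when the residues $\xi_j(x)$ and $\xi_j(u)$ are added. Like the groups in \cite[Theorem 1.1]{SDPS}, it contains a normal subgroup of translations, here $W$, and is transitive on the cosets of that subgroup.
\end{rem}

\section{Carry systems of small dimension}\label{sect:small}

Call an integer matrix $M$ \textit{liftable} if there is a matrix $\tilde M$ over $\Z/p^2\Z$, congruent to $M$ modulo $p$, in which every minor that vanishes modulo $p$ is zero.

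\begin{lem}\label{lem:matrix}
If a $d \times d'$ matrix $M$ is not liftable, then there is a carry system of dimension $d+d'$.
\end{lem}

\begin{proof}
Let $u_1,\dots,u_n \in U=\F_p^d$ be the $n=d+d'$ columns of $(I \mid M)$ modulo $p$. Let $\xi_1,\dots,\xi_m$ be all the nonzero linear forms on $U$, and fix lifts. Consider the linear equations
\begin{equation}\label{eq:incidence}
\tilde\xi_j(\tilde u_i)/p+\eta_j(u_i)+\xi_j(v_i)=0 \qquad \text{for all $i,j$ with $\xi_j(u_i)=0$}
\end{equation}
in the unknowns $v_i \in U$ and $\eta_j \in U^*$.

Suppose that there is a solution. Then the lifts $\tilde u_i+p\tilde v_i$ and $\tilde\xi_j+p\tilde\eta_j$ preserve every incidence $\xi_j(u_i)=0$ modulo $p^2$. After a change of basis of $(\Z/p^2\Z)^d$ that is trivial modulo $p$, the lifted vectors are the columns of a matrix $(I \mid \tilde M)$. If a square submatrix of $M$ is singular modulo $p$, then some $\xi_j$ is supported on its rows and annihilates its columns. The lift of $\xi_j$ has the same two properties with respect to $\tilde M$, and it has a unit coordinate. Hence the corresponding minor of $\tilde M$ is zero. This makes $M$ liftable, contrary to assumption.

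So \eqref{eq:incidence} is inconsistent. Hence there are $a_{ij} \in \F_p$, with $a_{ij}=0$ unless $\xi_j(u_i)=0$, such that
\[ \sum_i a_{ij}u_i=0 \text{ for all } j, \qquad \sum_j a_{ij}\xi_j=0 \text{ for all } i, \qquad \sum_{i,j} a_{ij}\,\tilde\xi_j(\tilde u_i)/p \neq 0. \]
Let $W=\{z \in \F_p^n: \sum_i z_iu_i=0\}$, which has dimension $d'$. Taking $\lambda_i$ to be the $i$th coordinate function and $w_j=(a_{1j},\dots,a_{nj})$ gives a carry system.
\end{proof}

Encoding arithmetic in incidences goes back to von Staudt. The number of representable matroids on $n$ elements is at most $2^{n^3/4}$ for large $n$ \cite{Nelson}, which suggests aiming for a cubic number of digits. We achieve this by letting each of $k^2$ minors record $k$ binary digits.

\begin{prop}\label{prop:matrix}
If $p<2^{k^3}$, then there is a $(5k+10) \times (5k+4)$ matrix that is not liftable.
\end{prop}

\begin{proof}
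Put $g_1=2$, $g_2=g_1^k$, and $g_3=g_2^k$. Expanding $p$ in base $g_2$, we write
\[ p=\sum_{0 \le i,j<k} a_{ij}\,g_2^ig_3^j, \qquad 0 \le a_{ij}<2^k. \]
Let $A=(a_{ij})$, and let $\mathbf b=(g_2^i)_{0 \le i<k}$ and $\mathbf c=(g_3^j)_{0 \le j<k}$ be column vectors. The square matrix
\[ N=\begin{pmatrix} I & A & 0\\ 0 & I & \mathbf c\\ \mathbf b^{T} & 0 & 0\end{pmatrix} \]
has order $2k+1$ and determinant $\mathbf b^{T}A\mathbf c=p$. Form $N'$ by appending to $N$, for each $g \in \{g_1,g_2,g_3\}$, the two rows
\begin{equation}\label{eq:rows}
(1,g,\dots,g^{k-1},0,\dots,0), \qquad (g,g^2,\dots,g^k,0,\dots,0).
\end{equation}
Let $\gamma_1,\dots,\gamma_{3k+2}$ be the list consisting of $1$, $1$, and the numbers $g^e$ with $g \in \{g_1,g_2,g_3\}$ and $1 \le e \le k$. Every $\gamma_l$ is an entry of $N'$, and every entry of $N'$ is the sum of a (possibly empty) sublist. Let $B$ be the $(3k+2) \times (2k+1)$ matrix whose $l$th row is constant and equal to $\gamma_l$. Writing $\mathbf 1$ for a block of ones, define the $(5k+10) \times (5k+4)$ matrix
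\[ M=\begin{pmatrix} 1 & \mathbf 1 & \mathbf 1\\ \mathbf 1 & N' & \mathbf 1\\ \mathbf 1 & B & I\end{pmatrix}. \]

Suppose that $M$ is liftable, with lift $\tilde M$. After scaling rows and columns by units congruent to $1$ modulo $p$, we may assume that the first row and the first column of $\tilde M$ consist of ones. The $1 \times 1$ minors show that each entry $0$ lifts to $0$. The $2 \times 2$ minors involving the first row show that equal entries in the same row have equal lifts. In particular, each entry $1$ lifts to $1$, and all entries in row $l$ of $B$ have the same lift $\tilde\gamma_l$.

Let $z=\sum_{l \in J}\gamma_l$ be an entry of $N'$. Its row and its column, together with the rows and columns of the identity block indexed by $J$, give a minor equal to $z-\sum_{l \in J}\gamma_l=0$. Hence this entry lifts to $\sum_{l \in J}\tilde\gamma_l$. In particular, $\tilde\gamma_l$ depends only on the integer $\gamma_l$, and it is the lift of every entry of $N'$ equal to $\gamma_l$.

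Since $2=1+1$, the number $g_1$ lifts to itself. The $2 \times 2$ minors of the rows \eqref{eq:rows} show that, if $g$ lifts to itself, then so do $g^2,\dots,g^k$. Applying this to $g_1$, $g_2$, and $g_3$ in turn, we find that $\tilde\gamma_l=\gamma_l$ in $\Z/p^2\Z$ for all $l$. Thus $N$ lifts to itself. But $\det N=p$ vanishes modulo $p$ and not modulo $p^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Take $k=\lceil(\log_2p)^{1/3}\rceil$. Proposition \ref{prop:matrix} and Lemma \ref{lem:matrix} give a carry system of dimension $10k+14$, and Theorem \ref{thm:transfer} applies.
\end{proof}

\begin{ex}
Let $p \ge 11$. Then $\Z_p^{34}$ is not a CI-group if $p<256$, $\Z_p^{44}$ is not a CI-group if $p<2^{27}$, and $\Z_p^{114}$ is not a CI-group if $p<2^{1000}$. The bound of Theorem \ref{thm:main}(i) is smaller than $2p+3$ for every $p \ge 17$.
\end{ex}

\begin{rem}\label{rem:mersenne}
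Special primes admit smaller systems. If $p=2^e-1$, then $2^e$ can be reached from $2$ by $O(\log e)$ multiplications. In the proof above, let the list consist of $1$, $1$, $2$, and the successive products $\beta\beta'$. Let $N'$ be block diagonal, with a block $\left(\begin{smallmatrix}1&\beta\\ \beta'&\beta\beta'\end{smallmatrix}\right)$ for each product and a final block $N=\left(\begin{smallmatrix}2^e&1\\1&1\end{smallmatrix}\right)$. The same argument gives $\rho_u(p)=O(\log\log p)$. Hence, if there are infinitely many Mersenne primes, the exceptional set in Corollary \ref{cor:main} cannot be removed.
\end{rem}

\section{$p$-groups containing the translations}\label{sect:pgroups}

In this section and the next, we fix $r \ge 2$, put
\[ a=r^2, \qquad b=a^r, \qquad D=b^r=r^{2r^2}, \]
and assume that $p>D^3$. We use repeatedly that a polynomial over $\F_p$ of degree less than $p$ is determined by its values, and that a nonzero polynomial of degree less than $D$ vanishes on a proportion less than $D/p$ of all points (the Schwartz--Zippel lemma).

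Let $V$ be a vector space over $\F_p$ of dimension $s \le r$. A \textit{$p$-overgroup} on $V$ is a $p$-subgroup $P \le \Sym(V)$ containing every translation $\tau_v$. Its \textit{suborbits} are the orbits of the stabilizer $P_0$. For $X \subseteq V$, put $\rad(X)=\{v: X+v=X\}$. The following facts are standard; see \cite[Sections 23 and 24]{Wielandt} or \cite[Section 2]{FK}.
\begin{itemize}
\item[(F1)] If $g \in P$ and $T$ is a suborbit, then $g(y+T)=g(y)+T$ for all $y \in V$.
\item[(F2)] If $X$ is a union of suborbits, then the subspaces $\langle X\rangle$ and $\rad(X)$ are $P_0$-invariant. The cosets of a $P_0$-invariant subspace are blocks of $P$. If $K_0 \le K$ are $P_0$-invariant subspaces, then the stabilizer of $K$ induces a $p$-overgroup on $K/K_0$, whose suborbits are the images of the suborbits contained in $K$.
\item[(F3)] (Schur's multiplier theorem.) If $T$ is a suborbit and $c \in \F_p^\times$, then $cT$ is a suborbit.
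\item[(F4)] There are coordinates on $V$ in which every $g \in P$ is \textit{unitriangular}, that is, $g(x)_i=x_i+f_i(x_1,\dots,x_{i-1})$ for all $i$.
\end{itemize}
To see (F4), note that the translation group is its own centralizer, so the center of $P$ contains some $\tau_w \neq 1$. Take $e_s=w$ and apply induction to $V/\langle w\rangle$.

\subsection{Unitriangular polynomial maps}

Let $d \in \{a,b\}$, and give $x_i$ the weight $d^{i-1}$. The weight of a polynomial is the largest weight of one of its monomials, so it bounds the degree. Let $\calU_d$ be the set of unitriangular polynomial maps in which each $f_i$ has weight less than $d^{i-1}$. This set contains every unitriangular map whose $f_i$ all have degree less than $d$. In particular, $\calU_a \subseteq \calU_b$.

\begin{lem}\label{lem:flow}
\leavevmode
\begin{itemize}
\item[(i)] If $h_1,\dots,h_m \in \calU_d$, then the $i$th coordinate of $h_1^{t_1}\cdots h_m^{t_m}(x)$ is a polynomial in $t_1,\dots,t_m$ and $x$ of weight at most $d^{i-1}$, where each $t_j$ has weight $1$.
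\item[(ii)] For $h \in \calU_b$, let $X_h(x)=\partial_th^t(x)|_{t=0}$. Then $X_h(x)_i$ involves only $x_1,\dots,x_{i-1}$, and, if $\deg X_h<a$, then $h \in \calU_a$.
\end{itemize}
\end{lem}

\begin{proof}
For $h \in \calU_d$, the operator $\Delta: f \mapsto f \circ h-f$ lowers weights. Since $d^{i-1}<p$, the formula
\[ h^t(x)_i=\sum_{k \le d^{i-1}}\binom tk \Delta^kx_i \]
proves (i) for $m=1$, and the general case follows by substitution. The same formula gives the first claim in (ii).

The identity $h^{t'+t}(x)=h^{t'}(h^t(x))$ has degree less than $p$, so it holds as an identity of polynomials. Differentiating it at $t'=0$ gives $\partial_th^t(x)=X_h(h^t(x))$. Suppose that $\deg X_h<a$, and use the weights $a^{i-1}$. If $h^t(x)_j$ has weight at most $a^{j-1}$ for all $j<i$, then $X_h(h^t(x))_i$ has weight less than $a^{i-1}$. On integrating, we see that $h^t(x)_i-x_i$ is $t$ times a polynomial of weight less than $a^{i-1}$. By induction this holds for all $i$, and setting $t=1$ gives $h \in \calU_a$.
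\end{proof}

\begin{lem}\label{lem:graph}
Let $H$ be a group of permutations contained in $\calU_b$, and let $O$ be an orbit of $H$. Then there are a set $J \subseteq \{1,\dots,s\}$ and polynomials $q_i$ of degree less than $D$ in the variables $y_J=(y_j)_{j \in J}$ such that
\[ O=\{y \in V: y_i=q_i(y_J) \text{ for all } i \notin J\}. \]
\end{lem}

\begin{proof}
Fix $x \in O$, and let $H^{(i)}$ be the subgroup of elements that leave the first $i-1$ coordinates of $x$ unchanged. The map $g \mapsto g(x)_i-x_i$ is a homomorphism $H^{(i)} \to \F_p$ with kernel $H^{(i+1)}$. Let $J=\{j_1<\dots<j_m\}$ be the set of indices for which it is onto, and for $j \in J$ choose $h_j \in H^{(j)}$ with image $1$. Then $O$ consists of the points
\[ y=h_{j_1}^{t_{j_1}}\cdots h_{j_m}^{t_{j_m}}(x), \qquad t \in \F_p^J. \]
Here $h_j$ is applied only to points whose first $j-1$ coordinates are those of $x$. On these points it acts as an element of $\calU_b$ in the variables $x_j,\dots,x_s$, with all weights divided by $b^{j-1}$. By Lemma \ref{lem:flow}(i) and substitution, $y_i$ is therefore a polynomial in $t$ of weight at most $b^{i-1}$, even when $t_j$ is given the weight $b^{j-1}$.

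For $j \in J$, it follows that $y_j$ is $t_j$ plus a polynomial in the earlier variables. Solving recursively, we express $t_j$ as a polynomial in $y_J$ of weight at most $b^{j-1}$, where $y_i$ has weight $b^{i-1}$. Substituting into the other coordinates gives the $q_i$.
\end{proof}

\subsection{Suborbits with trivial radical}

The next result is a finite analogue of the principle that a complex linear Lie algebra without elements of rank one is of finite type; see \cite{GQS}. We do not use that result.

\begin{prop}\label{prop:structure}
Let $P$ be a $p$-overgroup on $V$, and let $T$ be a suborbit.
\begin{itemize}
\item[(i)] If $\langle T\rangle=V$ and $\rad(T)=0$, then $P \subseteq \calU_a$ in the coordinates of {\rm (F4)}.
\item[(ii)] A linear form that is not identically zero on $T$ vanishes on at most $(D/p)|T|$ points of $T$.
\end{itemize}
\end{prop}

\begin{proof}
First, (i) in all dimensions up to $s$ implies (ii) in dimension $s$. Indeed, a form that is nonzero on $\rad(T)$ vanishes on exactly $|T|/p$ points of $T$. Any other form descends to $\langle T\rangle/\rad(T)$, where the image of $T$ is a spanning suborbit with trivial radical. By (i) and Lemma \ref{lem:graph}, the form is given on that image by a nonzero polynomial in $y_J$ of degree less than $D$.

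Since (i) is trivial for $s \le 1$, it remains to prove (i) for $s \ge 2$, assuming (ii) in dimension $s-1$. We do this in four steps.

\smallskip
\textit{Step 1: for each $w \neq 0$, the proportion of $x \in T$ with $x+\langle w\rangle \subseteq T$ is at most $1-1/(2r)$.}

Put $\delta(v)=1-|T \cap (T+v)|/|T|$. Then $\delta(v+v') \le \delta(v)+\delta(v')$, and $\delta$ is constant on suborbits by (F1). By (F3), the set
\[ \{v: \delta(cv)<1/(2r) \text{ for all } c \in \F_p\} \]
is a union of suborbits, so its span $K$ is $P_0$-invariant. Each element of $K$ is a sum of at most $r$ elements of this set, so $\delta<1/2$ on $K$. By averaging, $|T \cap (x+K)|>|K|/2$ for some $x \in T$. This intersection is an orbit of the stabilizer in $P_0$ of the block $x+K$, so its size is a power of $p$. Hence $x+K \subseteq T$, and $T+K=T$ by transitivity. Thus $K=0$, which proves the claim.

\smallskip
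\textit{Step 2: tangent spaces.}

The translation group lies in $\calU_a$ and is subnormal in $P$. It therefore suffices to prove that $H \subseteq \calU_a$ whenever $H \le P$ has a normal subgroup that contains the translations and lies in $\calU_a$. For such an $H$ and for $g \in H$, we have
\[ g(x)=(g\tau_{e_1}g^{-1})^{x_1}\cdots(g\tau_{e_s}g^{-1})^{x_s}(g(0)). \]
By Lemma \ref{lem:flow}(i), $g$ has degree at most $a^{s-1}<b$, so $H \subseteq \calU_b$.

Describe each orbit $O$ of the stabilizer $H_0$ as in Lemma \ref{lem:graph}. For $x \in O$, define the subspace
\[ W_x=\{w \in V: w_i=(\partial_{w_J}q_i)(x_J) \text{ for all } i \notin J\}, \]
where $\partial_v$ is the derivative in the direction $v$. If $w \in W_x$ for more than $(D/p)|O|$ points $x \in O$, then each polynomial $\partial_{w_J}q_i-w_i$ is zero, and so $O+\langle w\rangle=O$. Since $T$ is a union of $H_0$-orbits, Step 1 gives
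\begin{equation}\label{eq:tangent}
|\{x \in T: w \notin W_x\}| \ge \left(\frac1{2r}-\frac Dp\right)|T| \qquad \text{for all } w \neq 0.
\end{equation}

\smallskip
\textit{Step 3: there are points $x_{kl} \in T$, for $1 \le k \le s-1$ and $1 \le l \le s$, such that $\bigcap_lW_{x_{kl}}=0$ for each $k$, and such that $e_s,x_{1,l_1},\dots,x_{s-1,l_{s-1}}$ is a basis of $V$ for all $l_1,\dots,l_{s-1}$.}

We choose the points in lexicographic order. The point $x_{kl}$ must avoid the subspaces $\langle e_s,x_{1,l_1},\dots,x_{k-1,l_{k-1}}\rangle$. There are at most $r^r$ of these, and each is proper and contains $e_s$. Now $T$ maps onto a spanning suborbit of $V/\langle e_s\rangle$, with fibers of equal size. By (ii) in dimension $s-1$, each of these subspaces contains at most $(D/p)|T|$ points of $T$.

If $\bigcap_{l'<l}W_{x_{kl'}} \neq 0$, we also pick a nonzero $w$ in this intersection and require that $w \notin W_{x_{kl}}$. Since $(r^r+1)D/p<1/(2r)$, inequality \eqref{eq:tangent} shows that a suitable point exists. The intersection shrinks at each step until it is zero, so the claim follows.

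\smallskip
\textit{Step 4: the degree bound.}

Let $h \in H$, $X=X_h$, $x \in T$, and $y \in V$. By (F1) for $H$, the curve $\gamma(t)=h^t(y+x)-h^t(y)$ lies in the $H_0$-orbit of $x$. The polynomials $\gamma_i(t)-q_i(\gamma_J(t))$ have degree less than $D^2<p$, so they are zero. Differentiating at $t=0$ gives
\[ X(y+x)-X(y) \in W_x. \]
Consequently, the iterated difference of $X$ in the directions $x_{k1},\dots,x_{ks}$ takes its values in $\bigcap_lW_{x_{kl}}=0$. The homogeneous part of $X$ of top degree is therefore annihilated by the $s-1$ operators $\partial_{x_{k1}}\cdots\partial_{x_{ks}}$. It is also annihilated by $\partial_{e_s}$, since $X$ does not involve the last coordinate.

Regard these operators as $s$ forms in $s$ variables, of degrees $s,\dots,s,1$. By Step 3, they have no nontrivial common zero over $\overline{\F}_p$. They thus form a regular sequence, and the ideal that they generate contains every form of degree greater than $(s-1)^2$. If $\deg X$ exceeded $(s-1)^2$, then every partial derivative of order $\deg X$ would annihilate $X$, which is impossible because $\deg X<p$. Hence $\deg X<a$, and $h \in \calU_a$ by Lemma \ref{lem:flow}(ii).
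\end{proof}

\section{Proof of Theorem \ref{thm:converse}}\label{sect:converse}

We keep the notation of Section \ref{sect:pgroups} and let $V=\F_p^r$. Theorem \ref{thm:converse} follows at once from Propositions \ref{prop:linear} and \ref{prop:carry} below.

\subsection{Reduction to a linear problem}

\begin{prop}\label{prop:linear}
Suppose that $V$ is not a DCI-group. Then there are a map $\phi: V \to V$, pairs $(u_i,\lambda_i) \in (V \setminus \{0\}) \times V^*$, and scalars $c_i$, where $1 \le i \le n \le r^2+1$, such that
\begin{itemize}
\item[(i)] $\sum_i\lambda_i \otimes u_i=0$ and $\sum_ic_i \neq 0$, and
\item[(ii)] for each $i$ and each $y \in V$, the function $t \mapsto \lambda_i\phi(y+tu_i)$ is a polynomial of degree less than $D$, and it equals $tc_i$ when $y=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\phi$ be an isomorphism from $\Gamma=\Cay(V,S)$ to $\Cay(V,S')$, where no automorphism of $V$ maps $S$ to $S'$. Let $P$ be a Sylow $p$-subgroup of $\Aut(\Gamma)$ that contains the translations. By Sylow's theorem, after composing $\phi$ with an automorphism of $\Gamma$ and with a translation, we may assume that $\phi(0)=0$ and that $P'=\phi P\phi^{-1}$ also contains the translations. The suborbits of $P'$ are the sets $\phi(T)$, where $T$ is a suborbit of $P$. By (F1) applied to $\phi\tau_y\phi^{-1}$, we have $\phi(y+T)=\phi(y)+\phi(T)$. Thus $\phi$ is an isomorphism from $\Cay(V,T)$ to $\Cay(V,\phi(T))$.

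We next use multipliers to make $\phi$ commute with scalars. Let $q \neq p$ be prime. Modulo $q$, the number of walks of length $q$ from $0$ to $v$ in $\Cay(V,T)$ is $1$ if $v \in qT$ and is $0$ otherwise. Hence $\phi(qT)=q\phi(T)$, and so $\phi(cT)=c\phi(T)$ for all $c \in \F_p^\times$. Let $\mu$ be multiplication by a primitive root $c$, and let $\mu'=\phi^{-1}\mu\phi$. Both maps fix $0$ and send each $\Cay(V,T)$ to $\Cay(V,cT)$.

The group $\bigcap_T\Aut(\Cay(V,T))$ is the $2$-closure of $P$, and the $2$-closure of a $p$-group is a $p$-group (see \cite[Section 2.1]{FK}). It lies between $P$ and $\Aut(\Gamma)$, so it equals $P$. It follows that $\mu$ normalizes $P_0$ and that $\mu^{-1}\mu' \in P_0$. By the Schur--Zassenhaus theorem in $P_0\langle\mu\rangle$, some $g \in P_0$ satisfies $g^{-1}\mu'g \in \langle\mu\rangle$. Reducing modulo $P_0$ shows that $g^{-1}\mu'g=\mu$. We replace $\phi$ by $\phi g$. This preserves the properties above, and now $\phi(tx)=t\phi(x)$ for all $t \in \F_p$ and $x \in V$.

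Let $\calP$ be the set of pairs $(u,\lambda) \in (V \setminus \{0\}) \times V^*$ such that $\lambda$ vanishes on $\rad(T')$, where $T'$ is the suborbit of $P'$ containing $\phi(u)$. Given such a pair and $y \in V$, put
\[ h=\tau_{\phi(y)}^{-1}\,\phi\,\tau_u\,\phi^{-1}\,\tau_{\phi(y)} \in P'. \]
Then $h^t(0)=\phi(y+tu)-\phi(y)$. Since $h(0) \in T'$, the element $h$ stabilizes the block $\langle T'\rangle$. By (F2) and Proposition \ref{prop:structure}(i), it acts on $\langle T'\rangle/\rad(T')$ as an element of $\calU_a$. By Lemma \ref{lem:flow}(i), $t \mapsto \lambda\phi(y+tu)$ has degree less than $D$. For $y=0$ it equals $t\lambda\phi(u)$.

Finally, consider the equations
\[ \lambda(Lu)=\lambda\phi(u), \qquad (u,\lambda) \in \calP, \]
in an unknown linear map $L: V \to V$. A solution would satisfy $Lu \in \phi(u)+\rad(T') \subseteq T'$ for every $u \neq 0$. It would therefore be injective and would map each suborbit $T$ onto $\phi(T)$, and hence $S$ onto $S'$. So the system is inconsistent. It has $r^2$ unknowns, so some linear combination of at most $r^2+1$ equations has zero left side and nonzero right side. Absorbing the coefficients into the forms $\lambda$ gives the required pairs, with $c_i=\lambda_i\phi(u_i)$.
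\end{proof}

\subsection{Logarithms in the group algebra}

If $\phi$ were a polynomial map of degree less than $p$, then its derivative $L$ at $0$ would satisfy $\lambda_i(Lu_i)=c_i$, contradicting Proposition \ref{prop:linear}(i). We will show that, in the absence of a carry system, there is a substitute for this derivative. We need a containment of ideals, whose proof is the Frobenius argument of Hochster and Huneke \cite{HH}.

\begin{lem}\label{lem:HH}
Let $Q_1,\dots,Q_m$ be ideals of a regular local ring of characteristic $p$, each generated by $r$ elements, and let $J=\bigcap_jQ_j$. Then $\bigcap_jQ_j^{rk} \subseteq J^k$ for all $k \ge 1$.
\end{lem}

\begin{proof}
For a power $q$ of $p$, let $I^{[q]}$ be the ideal generated by the $q$th powers of the elements of $I$. The Frobenius map of a regular ring is flat \cite{Kunz}, so $J^{[q]}=\bigcap_jQ_j^{[q]}$, and $(I^{[q]}:e^q)=(I:e)^{[q]}$ for all $I$ and $e$.

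Let $e \in \bigcap_jQ_j^{rk}$ be nonzero. Then $e^{\lceil q/k\rceil} \in Q_j^{rq} \subseteq Q_j^{[q]}$ for each $j$, so $e^{\lceil q/k\rceil} \in J^{[q]}$ and $e^{q+k} \in (J^k)^{[q]}$. Thus $e^k \in (J^k:e)^{[q]}$ for all $q$. Since $e^k \neq 0$, Krull's intersection theorem shows that $(J^k:e)$ is the unit ideal.
\end{proof}

\begin{prop}\label{prop:carry}
Given the data in the conclusion of Proposition \ref{prop:linear}, there is a carry system with $\dim U, \dim W \le r$ and $n,m \le r^2+1$.
\end{prop}

\begin{proof}
Let $U=V$ and $W=V/\bigcap_i\ker\lambda_i$, so that the $\lambda_i$ span $W^*$. Call $(\xi,w) \in U^* \times W$ \textit{admissible} if $\lambda_i(w)\xi(u_i)=0$ for all $i$. Fix lifts $\tilde u_i \in \Z^r$, and for an admissible pair put
\[ \theta(\xi,w)=\sum_i\lambda_i(w)\,\tilde\xi(\tilde u_i)/p \in \F_p. \]
This does not depend on $\tilde\xi$, because $\sum_i\lambda_i(w)u_i=0$. Replacing each $\tilde u_i$ by $\tilde u_i+p\tilde v_i$ adds $\langle\omega,w \otimes \xi\rangle$ to $\theta(\xi,w)$, where $\omega=\sum_i\lambda_i \otimes v_i$ can be any element of $W^* \otimes U$. Consider the equations
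\[ \theta(\xi,w)+\langle\omega,w \otimes \xi\rangle=0, \qquad (\xi,w) \text{ admissible}, \]
which have at most $r^2$ unknowns. If they are inconsistent, then, after scaling the vectors $w$, at most $r^2+1$ admissible pairs satisfy $\sum_jw_j \otimes \xi_j=0$ and $\sum_j\theta(\xi_j,w_j) \neq 0$. This is the carry system we want. We may therefore assume that the lifts have been chosen so that $\theta$ vanishes on all admissible pairs. We will deduce that $\sum_ic_i=0$, which is a contradiction.

\smallskip
\textit{Step 1: the logarithm.}

Let $R$ be the localization of the Laurent polynomial ring $\F_p[\Z^r]$ at its augmentation ideal. This is a regular local ring. We write $[z]$ for the group element $z \in \Z^r$. For a subspace $K \le U$, let $\Lambda_K$ be its preimage in $\Z^r$, and let $\fa_K$ be the kernel of $R \to \F_p[U/K]$. This ideal is generated by the $r$ elements $[z]-1$, where $z$ runs over a basis of $\Lambda_K$, and $\fa_K+\fa_{K'}=\fa_{K+K'}$. Define
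\[ \ell(z)=\sum_{k=1}^{p-1}\frac{(-1)^{k-1}}k([z]-1)^k. \]
The functional equation of the logarithm holds for this truncation in degrees less than $p$. Hence $\ell$ induces a group homomorphism $\Lambda_K \to R/\fa_K^p$, which vanishes on $p\Lambda_K$. We claim that
\begin{equation}\label{eq:local}
\sum_i\lambda_i(w)\,\ell(\tilde u_i) \in \fa_K^p \qquad \text{if $K$ contains every $u_i$ with $\lambda_i(w) \neq 0$.}
\end{equation}
Indeed, let $a_i \in \{0,\dots,p-1\}$ represent $\lambda_i(w)$. Then $\sum_ia_i\tilde u_i=pz$ for some $z \in \Z^r$. If $\xi$ vanishes on $K$, then $(\xi,w)$ is admissible, and $\tilde\xi(z)$ reduces modulo $p$ to $\theta(\xi,w)=0$. So $z \in \Lambda_K$, and \eqref{eq:local} follows.

\smallskip
\textit{Step 2: interpolation.}

Let $Z=\{z \in \F_p^n: \sum_iz_i\lambda_i=0\}$, so that $Z^\perp=\{(\lambda_i(w))_i: w \in W\}$. A \textit{flat} is a nonzero subspace spanned by some of the $u_i$. There are at most $\nu=n^r$ flats. Put $N_d=D(2r\nu)^{d-1}$. Since $2r\nu \le r^{3r+2}$, we have $N_d \le r^{5r^2}<p$ for $d \le r$. We show by downward induction on $d$ that there is $h=(h_i) \in Z \otimes R \subseteq R^n$ with
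\begin{equation}\label{eq:star}
h_i \equiv \ell(\tilde u_i) \pmod{\fa_K^{N_d}} \qquad \text{for every flat $K \ni u_i$ of dimension at least $d$.}
\end{equation}
For $d=r+1$ we take $h=0$.

Suppose that $h$ satisfies \eqref{eq:star} for $d+1$, and write $N=N_d$. Fix a flat $K$ of dimension $d$, let $I=\{i: u_i \in K\}$, and put $e_i=h_i-\ell(\tilde u_i)$ for $i \in I$. With $K'$ running over the flats other than $K$ of dimension at least $d$, set
\[ J=\bigcap_{K'}\fa_{K+K'}, \qquad \fb=\prod_{K'}\fa_{K'}, \]
both being $R$ if there is no such flat. Each $K+K'$ is a flat of dimension greater than $d$, so $e_i \in \fa_{K+K'}^{2r\nu N}$. By Lemma \ref{lem:HH}, $e_i \in J^{2\nu N}$. Moreover, $J^\nu \subseteq \prod_{K'}(\fa_K+\fa_{K'}) \subseteq \fa_K+\fb$, so $e_i \in \fa_K^N+\fb^N$. Choose $e_i' \in \fb^N$ with $e_i' \equiv e_i \pmod{\fa_K^N}$.

Let $Z_I$ be the projection of $Z$ to $\F_p^I$. Its orthogonal complement consists of those vectors $(\lambda_i(w))_i$ that are supported on $I$. For such a $w$ we have $\sum_i\lambda_i(w)h_i=0$, and so $\sum_{i \in I}\lambda_i(w)e_i \in \fa_K^N$ by \eqref{eq:local}. Thus, modulo $\fa_K^N$, the vector $e'=(e_i')$ lies in $Z_I \otimes R$.

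Choose a linear map $\sigma: \F_p^I \to Z$ such that $\sigma(z)$ projects to $z$ whenever $z \in Z_I$, and let $h^K=(\sigma \otimes 1)(e') \in Z \otimes R$. All coordinates of $h^K$ lie in $\fb^N$, and hence in $\fa_{K'}^N$ for every $K'$ as above. Also $h^K_i \equiv e_i \pmod{\fa_K^N}$ for $i \in I$. Therefore $h-\sum_Kh^K$, where the sum is over all flats of dimension $d$, satisfies \eqref{eq:star} for $d$.

\smallskip
\textit{Step 3: the contradiction.}

Take $h$ as in \eqref{eq:star} with $d=1$. The ring $R$ acts by translations, through $\F_p[U]$, on the functions $U \to \F_p$. Put $f_i=\lambda_i\phi$. By Proposition \ref{prop:linear}(ii), $f_i$ is annihilated by $([\tilde u_i]-1)^D$, and hence by $\fa_{\langle u_i\rangle}^D$. Since $f_i(tu_i)=tc_i$, we obtain
\[ (h_if_i)(0)=(\ell(\tilde u_i)f_i)(0)=c_i. \]
On the other hand, $\sum_iz_if_i=0$ for every $z \in Z$, so $\sum_ih_if_i=0$. Thus $\sum_ic_i=0$, as claimed.
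\end{proof}

For all large primes, without exception, the problem is now reduced to one about carry systems, up to a factor of $2$.

\begin{cor}\label{cor:kappa}
Let $\kappa(p)$ be the least dimension of a carry system over $\F_p$. For all sufficiently large primes $p$,
\[ \kappa(p)/2 \le \rho(p) \le \rho_u(p) \le \kappa(p). \]
\end{cor}

\begin{proof}
The last inequality is Theorem \ref{thm:transfer}. By Theorem \ref{thm:main}(i), $r=\rho(p)$ is $O((\log p)^{1/3})$, so $r^{6r^2}<p$ when $p$ is large. Theorem \ref{thm:converse} then gives $\kappa(p) \le 2r$.
\end{proof}

\section{Counting the exceptional primes}\label{sect:count}

Greenleaf \cite{Greenleaf} proved that, for a fixed system of integer polynomials and all but finitely many primes $p$, every zero modulo $p$ lifts to a $p$-adic zero. For lifting modulo $p^2$, we need a bound on the number of exceptional primes that is only exponential in the number of variables. The elimination step below follows Jelonek's proof of the effective Nullstellensatz \cite{Jelonek}. We write $\|f\|$ for the sum of the absolute values of the coefficients of $f$. All implied constants in this section are absolute.

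\begin{lem}\label{lem:critical}
Let $\Phi \in \Z[x_1,\dots,x_m]$ be nonzero and of degree at most $5$. Call a prime $p$ critical if, for some $x \in \Z^m$, it divides $\Phi(x)$ and all $\partial_i\Phi(x)$, while $p^2$ does not divide $\Phi(x)$. Then
\[ \sum_{p \text{ critical}}\log_2p \le 2^{O(m)}\log_2(2\|\Phi\|). \]
\end{lem}

\begin{proof}
Let $Y \subseteq \CC^{2m}$ be the Zariski closure of the set of points $(x,\nabla\Phi(x)/\Phi(x))$ with $\Phi(x) \neq 0$. It is irreducible of dimension $m$ and is defined over $\mathbb Q$. It is a component of the zero set of the $m$ polynomials $\Phi y_i-\partial_i\Phi$, so its degree is at most $6^m$ by B\'ezout's inequality.

The function $\Phi$ has no zero on $Y$. Otherwise there would be a holomorphic arc $(x(t),y(t))$ in $Y$ along which $\Phi$ has an isolated zero at $t=0$. The logarithmic derivative of $\Phi(x(t))$ would then have a pole at $0$, whereas it equals $y(t) \cdot x'(t)$.

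Next we choose integer linear forms $l_1,\dots,l_m$ on $\CC^{2m}$ with no common zero on the part of the projective closure of $Y$ at infinity. That part has dimension $m-1$, and we cut it with one hyperplane at a time. At each stage there are at most $6^m$ components, and it suffices to avoid one chosen point on each. Some form $\sum_{k=1}^{2m}t^{k-1}z_k$, with $t$ an integer between $1$ and $2m6^m$, does so. The resulting map $l=(l_1,\dots,l_m): Y \to \CC^m$ is finite, and its coefficients are at most $2^{O(m^2)}$.

The map $(l,\Phi): Y \to \CC^{m+1}$ is then also finite. Its image is thus a closed irreducible hypersurface, the zero set of a primitive irreducible polynomial $\Pi \in \Z[T_1,\dots,T_{m+1}]$. Since $\Phi$ does not vanish on $Y$, the polynomial $\Pi(T_1,\dots,T_m,0)$ has no complex zero, so it is a nonzero integer $\alpha$. If $p$ is critical, as shown by $x$, then $(x,\nabla\Phi(x)/\Phi(x))$ is a $p$-integral point of $Y$ at which $\Phi \equiv 0 \pmod p$. Reducing $\Pi(l,\Phi)=0$ modulo $p$ shows that $p$ divides $\alpha$.

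It remains to bound $\alpha$. The $m+2$ integer polynomials
\[ \Phi, \qquad \Phi^2, \qquad \Phi \cdot l_i(x,\nabla\Phi/\Phi) \quad (1 \le i \le m) \]
have degree at most $10$ and norm at most $B=2^{O(m^2)}\|\Phi\|^2$. Let $E=2(m+1)10^m$. There are $L=\binom{E+m+1}{m+1}$ monomials of degree $E$ in these polynomials. They lie in a space of dimension
\[ \binom{10E+m}m \le 10^m\binom{E+m}m \le L/2, \]
and their coefficients are at most $B^E$ in absolute value. By Siegel's lemma \cite[Lemma 2.9.1]{BG}, they satisfy a nontrivial linear relation with integer coefficients of absolute value at most $LB^E$.

Dividing this relation by $\Phi^E$ gives a nonzero $Q \in \Z[T_1,\dots,T_{m+1}]$, with the same coefficients, such that $Q(l,\Phi)=0$ on $Y$. By Gauss's lemma, $Q=\Pi Q'$ for an integer polynomial $Q'$. The homogeneous part of $Q$ of lowest degree is $\alpha$ times that of $Q'$. Hence $|\alpha| \le LB^E \le 2^{E+m+1}B^E$, and the result follows.
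\end{proof}

\begin{prop}\label{prop:lift}
Let $f_1,\dots,f_s \in \Z[x_1,\dots,x_N]$ have degree at most $4$, and let $H=2+\sum_j\|f_j\|$. Let $\mathcal E$ be the set of primes $p$ for which some common zero of the $f_j$ in $\F_p^N$ does not lift to a common zero modulo $p^2$. Then
\[ \sum_{p \in \mathcal E}\log_2p \le 2^{O(N)}\log_2H. \]
\end{prop}

\begin{proof}
Regard $f=(f_j)$ as a column vector. Let $p \in \mathcal E$, and let $x \in \Z^N$ represent a zero that does not lift. By Taylor's formula, the vector $f(x)/p \in \F_p^s$ is not in the span of $\partial_1f(x),\dots,\partial_Nf(x)$. Let $K$ be the subspace spanned by all $N+1$ of these vectors.

Let $A$ be a uniformly random $(2N+2) \times s$ matrix with entries in $\{0,1\}$. A random row is nonzero on a given nonzero vector of $\F_p^s$ with probability at least $1/2$. So, as long as the common kernel in $K$ of the earlier rows is nonzero, the next row lowers its dimension with probability at least $1/2$. Since $\dim K \le N+1$, the matrix $A$ is injective on $K$ with probability at least $1/2$.

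When it is injective, there is $c \in \Z^{2N+2}$ such that $c^TA\,\partial_kf(x) \equiv 0$ for all $k$ and $c^TAf(x)/p \not\equiv 0$ modulo $p$. Then $p$ is critical for the polynomial
\[ \Phi_A(x,c)=c^TAf(x), \]
which has $3N+2$ variables, degree at most $5$, and norm at most $(2N+2)H$. Averaging over $A$, we see that $\sum_{p \in \mathcal E}\log_2p$ is at most twice the bound of Lemma \ref{lem:critical} for such polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We may assume that $r \ge 2$. The primes $p \le r^{6r^2}$ contribute at most $r^{12r^2}=2^{O(r^3)}$ to the sum. For every other prime with $\rho(p) \le r$, Theorem \ref{thm:converse} gives a carry system. After padding with zeros, we may assume that $U=W=\F_p^r$ and $n=m=r^2+1$.

By (C1), the $N=4r(r^2+1)$ coordinates of the $u_i$, $\lambda_i$, $\xi_j$, and $w_j$ form a common zero modulo $p$ of the quartic polynomials
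\[ f_{ij}=\lambda_i(w_j)\,\xi_j(u_i), \qquad 1 \le i,j \le r^2+1, \]
which do not depend on $p$. This zero does not lift modulo $p^2$. Indeed, a lift would have $\tilde\xi_j(\tilde u_i) \equiv 0 \pmod{p^2}$ whenever $\lambda_i(w_j) \neq 0$, contrary to (C3). Since $\|f_{ij}\|=r^2$, Proposition \ref{prop:lift} bounds the contribution of these primes by $2^{O(r^3)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}(ii), at most $2^{Cr^3}$ primes have $\rho(p) \le r$. Take $c=(\varepsilon/C)^{1/3}$ and $r=\lfloor c(\log_2x)^{1/3}\rfloor$. Then all but at most $x^\varepsilon$ primes satisfy $\rho(p)>c(\log_2x)^{1/3}$. Together with Theorem \ref{thm:main}(i), this proves the first statement.

For the second, let $k=\lfloor(r-14)/10\rfloor$. By Theorem \ref{thm:main}(i), $\Z_p^r$ is not a CI-group for any prime $p$ with $11 \le p<2^{k^3}$, and by Chebyshev's estimate there are $2^{\Omega(r^3)}$ such primes. The upper bound $2^{Cr^3}$ was noted above.
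\end{proof}

\section{Future Work}\label{sect:future}

Our results give the order of magnitude of $\rho(p)$ for almost all primes, but not its exact value. The following questions remain.

\begin{itemize}
\item[(1)] Does $\rho(p)/(\log_2p)^{1/3}$ tend to a limit along a set of primes of density one? We have not tried to optimize the constant $10$ in Theorem \ref{thm:main}(i).
\item[(2)] For every odd prime, Theorem \ref{thm:main}(ii) gives $\rho(p) \ge (C^{-1}\log_2\log_2p)^{1/3}$. Remark \ref{rem:mersenne} suggests that $\rho(p)$ is sometimes far below its typical size. Can one prove unconditionally that $\liminf\rho(p)/(\log p)^{1/3}=0$?
\item[(3)] Can the factor $2$ in Corollary \ref{cor:kappa} be removed? A positive answer would imply that, for large $p$, an elementary abelian $p$-group is a CI-group if and only if it is a DCI-group.
\item[(4)] The graphs in Section \ref{sect:transfer} were not designed to be strongly regular. Can carries be used to transfer a difference set or a partial difference set to a group that is not reached by the automorphism twists of \cite{SDPS}?
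\end{itemize}

\end{document}
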